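# The Poisson boundaries of Thompson's groups F, T and V

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every probability measure with finite first moment on Thompson's group $F$ or $T$, the Poisson boundary is the space of limit configurations of slope jumps. No nondegeneracy is assumed, so the theorem covers all subgroups. It follows that the two boundaries of $F$ constructed by Kaimanovich both equal the Poisson boundary. We also identify the Poisson boundary of every nonelementary countable group of piecewise affine circle homeomorphisms, under finite entropy and a sharp logarithmic moment condition, and of every finitely supported random walk on $V$. As an application, the Liouville property of a finitely generated subgroup of $V$ does not depend on the symmetric finitely supported generating measure.

## 1. Introduction

Let $\mu$ be a probability measure on a countable group $G$. Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n$. We call $\mu$ *nondegenerate* if its support generates $G$ as a semigroup.

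A *boundary variable* is a random element $\beta=\beta(g_1,g_2,\dots)$ of a standard Borel $G$-space such that almost surely
$$\beta=w_n\beta^{(n)},\qquad\text{where }\beta^{(n)}=\beta(g_{n+1},g_{n+2},\dots).$$
Its law $\nu$ defines a quotient of the Poisson boundary. We say that $\beta$ *is the Poisson boundary* if this quotient is an isomorphism. Equivalently, every bounded $\mu$-harmonic function on the semigroup generated by $\operatorname{supp}\mu$ has the form $g\mapsto\int\varphi(gb)\,d\nu(b)$.

Let $\mathbb D=\mathbb Z[1/2]/\mathbb Z$. Thompson's group $T$ consists of the piecewise affine homeomorphisms of $\mathbb R/\mathbb Z$ that preserve $\mathbb D$, have breakpoints in $\mathbb D$, and have slopes in $2^{\mathbb Z}$. The group $F$ is the stabilizer of $0$. The group $V$ is defined below. All three are finitely generated [CFP], and moments refer to word length. Throughout, circle homeomorphisms preserve orientation, and "piecewise" means with finitely many pieces.

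For a piecewise affine homeomorphism $g$, put
$$J_g(x)=\log_2\frac{g'(x+)}{g'(x-)},\qquad C_g=J_{g^{-1}}.$$
Let $C_\infty(x)$ be the eventual value of the sequence $C_{w_n}(x)$ if it is eventually constant, and the symbol $*$ otherwise. We call $C_\infty$ the *limit configuration*.

### Previous results

Kaimanovich [K17], in work announced in 2003, constructed two nontrivial boundaries for finitely supported nondegenerate walks on $F$. One is the limit configuration. The other is the *end field*, which assigns to each dyadic $x\in(0,1)$ the end of the Schreier graph to which $w_n^{-1}x$ converges. He left open how the two are related and whether either is the Poisson boundary.

Mishchenko [Mi] gave another proof of nontriviality. Stankov [S1, S2] extended both constructions to measures with finite first moment. Mönch [Mö] identified the boundary of the Markov chain that the simple random walk induces on a single dyadic point. The recent proof that $F$ is nonamenable [OAI] shows that every nondegenerate walk on $F$ has nontrivial boundary, but does not describe that boundary. We do not use it.

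Gilabert Vio, Kravaris and Silva [GKS] proved that the circle is not the Poisson boundary of $T$ for nondegenerate measures of finite entropy. They also constructed $C_\infty$, the *breakpoint boundary*, for minimal, proximal, topologically nonfree piecewise affine groups, when the expected number of breakpoints is finite.

To our knowledge, the Poisson boundary had not been identified for any finitely supported nondegenerate walk on $F$, $T$ or $V$.

### New results

**Theorem A.** *For every probability measure on $T$ with finite first moment, $C_\infty$ is the Poisson boundary. In particular, this holds for every measure with finite first moment on $F$, or on any other finitely generated subgroup of $T$.*

For nondegenerate measures on $F$ or $T$, the symbol $*$ does not occur on $(0,1)$. For measures on $F$, the coordinate $C_\infty(0)$ is deterministic and can be dropped.

**Corollary A′.** *For every nondegenerate measure on $F$ with finite first moment, Kaimanovich's configuration boundary and his end-field boundary are both the Poisson boundary.*

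The next theorem needs no arithmetic assumption on slopes or breakpoints. Write $\operatorname{Br}(g)$ for the set of breakpoints of $g$. The projective version of $C_g$ is defined in Section 3.

**Theorem B.** *Let $G$ be a countable group of circle homeomorphisms with no invariant probability measure. Assume that either*

*(i) $G$ is piecewise affine on $\mathbb R/\mathbb Z$, or*

*(ii) $G$ is piecewise projective on $\mathbb{RP}^1$, and some nontrivial element is the identity on an arc.*

*Let $\mu$ be nondegenerate, with finite entropy and*
$$\sum_g\mu(g)\log(1+|\operatorname{Br}(g)|)<\infty .$$
*Then almost surely $C_{w_n}$ stabilizes at every point, and its limit $C_\infty$ is the Poisson boundary.*

Even for $G=T$, the logarithm cannot be replaced by any smaller power of it (Section 5.2).

For a finite binary word $u$, let $\iota_u:\{0,1\}^{\mathbb N}\to\{0,1\}^{\mathbb N}$ be the map $\omega\mapsto u\omega$. Let $\mathcal A$ be the set of all these maps. The group $V$ consists of the homeomorphisms $g$ of $\{0,1\}^{\mathbb N}$ such that $g\iota_u\in\mathcal A$ for all but finitely many $u$. It acts on the countable set $Y=\bigcup_{g\in V}g\mathcal A$. This is the action behind the Haagerup property of $V$ [Fa, Hu]. Define the *limit atlas*
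$$\mathcal A_\infty=\{y\in Y:\ y\in w_n\mathcal A\text{ for all large }n\}.$$

**Theorem C.** *The limit atlas is the Poisson boundary of $(V,\mu)$ in each of the following cases:*

*(a) $\mu$ is nondegenerate, with finite entropy and finite logarithmic moment;*

*(b) $\mu$ is an arbitrary finitely supported measure.*

A walk is *Liouville* if its Poisson boundary is trivial. The stability problem asks whether this property is independent of the symmetric finitely supported generating measure (see [K17, Section 1]).

**Corollary D.** *The stability problem has a positive answer for every finitely generated subgroup of $V$, and hence of $F$ and $T$.*

We do not treat general non-dyadic groups with an invariant probability measure, such as arbitrary piecewise affine groups of the interval.

### The idea

By Kaimanovich's entropy criterion, it suffices to recover $w_n$ from $C_\infty$ and $o(n)$ further bits. For lamplighter groups [Er, LP, FS], one does this by following the walk in the base group. Here there is no smaller base group to follow.

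Instead we regard $w_n$ as the solution of an equation. Where the steps after time $n$ create no breakpoint, we have $J_{w_n}(x)=-C_\infty(w_nx)$. Where the first $n$ steps create none, we have $J_{w_n}(x)=0$. An equation $J_f(x)=\Phi(x,f(x))$ has at most one solution with a given initial germ. So we mainly have to say where each of the two rules applies, and this turns out to cost only $o(n)$ bits.

## 2. Three probabilistic lemmas

We write $H(\mu)$ for the Shannon entropy of $\mu$. It is finite if $\mu$ has finite first moment on a finitely generated group.

Let $(\check w_n)$ be an independent walk with step law $\check\mu(g)=\mu(g^{-1})$. We mark its boundary variables with a check. For every boundary variable $\beta$,
$$(w_n^{-1},\beta^{(n)})\ \text{ has the same law as }\ (\check w_n,\beta).\tag{1}$$

The first lemma is a form of Kaimanovich's criterion. It requires no nondegeneracy.

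**Lemma 1.** *Let $H(\mu)<\infty$ and let $\beta$ be a boundary variable. Suppose that for every $\eta>0$ there are $\beta$-measurable sets $\Lambda_n\subset G$ with*
$$\limsup_n\ \mathbb P\big(w_n\in\Lambda_n,\ |\Lambda_n|\le e^{\eta n}\big)>0 .$$
*Then $\beta$ is the Poisson boundary.*

*Proof.* Put $p_n(g)=\mathbb P(w_n=g\mid\beta)$. By [K00, Theorems 4.5 and 4.6], $-\frac1n\log p_n(w_n)$ converges almost surely to a constant $h$, and $\beta$ is the Poisson boundary if and only if $h=0$. If $h>0$, take $\eta=h/3$. The displayed probability is then at most $\mathbb P(p_n(w_n)>e^{-2\eta n})+e^{-\eta n}$, which tends to $0$. ∎

In the next two lemmas, $G$ acts on a countable set $X$, and a finite set $\Delta(g)\subset X$ is given for each $g\in G$. Put
$$N=|\Delta(g_1)|,\qquad E_k=w_{k-1}\Delta(g_k),$$
$$E_{\le n}=\bigcup_{k\le n}E_k,\qquad E_{>n}=\bigcup_{k>n}E_k,\qquad E=\bigcup_{k\ge 1}E_k .$$

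Lemma 2 is the analogue of the fact that few of the lamps visited before time $n$ change afterwards (compare [LP, FS]). It needs no transience.

**Lemma 2.** *If $\mathbb EN<\infty$, then $\mathbb E|E_{\le n}\cap E_{>n}|=o(n)$.*

*Proof.* Let $r(k)$ be the expected number of $x\in E_1$ for which $\inf\{i>1:x\in E_i\}$ is finite and greater than $k+1$. By dominated convergence, $r(k)\to0$.

Classify the points $x\in E_{\le n}\cap E_{>n}$ by the last $j\le n$ with $x\in E_j$. Translating by $w_{j-1}^{-1}$ shows that class $j$ has expected size $r(n-j)$. The total is $r(0)+\dots+r(n-1)=o(n)$. ∎

**Lemma 3.** *Assume that $H(\mu)<\infty$, that $\mathbb E\log(1+N)<\infty$, and that the group generated by $\operatorname{supp}\mu$ has no invariant mean on $X$.*

*(a) Almost surely each $x\in X$ belongs to only finitely many $E_k$. Moreover, $\mathbb P(x\in E)\to0$ as $x$ leaves every finite subset of $X$.*

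*(b) For every finite $Z\subset X$ there are deterministic sets $L_n\subset X$ such that, for every $\eta>0$,*
$$\mathbb P\big(w_nZ\subset L_n,\ |E\cap L_n|\le e^{\eta n}\big)\longrightarrow1 .$$

*Proof.* The operator $P=\sum_g\mu(g)g$ on $\ell^2(X)$ has spectral radius less than $1$. Indeed, otherwise it has an approximate eigenvalue of modulus $1$, so there are unit vectors $f_j$ with $\langle P|f_j|,|f_j|\rangle\to1$. The vectors $|f_j|$ are then asymptotically invariant under each element of $\operatorname{supp}\mu$, and the $|f_j|^2$ accumulate on an invariant mean.

Hence $\|P^k\|\le c\rho^k$ for some $c$ and some $\rho\in(0,1)$. For finite $K,L\subset X$, this gives $\mathbb E|w_kK\cap L|\le c\rho^k\sqrt{|K||L|}$. Conditioning on $g_{k+1}$, we obtain
$$\mathbb P(E_{k+1}\cap L\ne\emptyset)\le\mathbb E\min\big(1,c\rho^kN\sqrt{|L|}\big).\tag{2}$$
The logarithmic moment implies that
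$$\sum_k\mathbb E\min(1,c'\theta^kN)<\infty\qquad\text{for all }c'>0,\ \theta\in(0,1).\tag{3}$$

For (a), apply Borel–Cantelli to (2) with $L=\{x\}$. The resulting summable bound is uniform in $x$. For fixed $k$ we have $\mathbb P(x\in E_k)\to0$ as $x\to\infty$, because $E_k$ is finite. Dominated convergence gives the second assertion.

For (b), let $G_n$ be the set of products $h_1\cdots h_n$ with $\prod_i\mu(h_i)\ge e^{-(H(\mu)+1)n}$. Then $|G_n|\le e^{(H(\mu)+1)n}$, and $\mathbb P(w_n\in G_n)\to1$ by the law of large numbers. Put $L_n=G_nZ$, and choose an integer $M$ with $\rho^{Mn}|L_n|\le1$ for all $n\ge1$.

For $k\ge Mn$ we have $\rho^k\sqrt{|L_n|}\le\rho^{k/2}$. So (2) and (3) give $\mathbb P(E_{>Mn}\cap L_n\ne\emptyset)\to0$. Finally, the logarithmic moment gives $\log(1+|E_k|)=o(k)$ almost surely, so $|E_{\le Mn}|\le e^{o(n)}$. ∎

If $X$ maps equivariantly to a compact space with no invariant probability measure, then $X$ has no invariant mean. This is how we will check the last hypothesis of Lemma 3.

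## 3. Configurations and unique continuation

A *model map* is an affine map in the piecewise affine setting, and a projective map in the piecewise projective setting.

A *chart* at a point $x$ of the circle is a germ at $x$ of an increasing homeomorphism $\phi$ into $\mathbb R$ that is a model map on each side of $x$. A *structure* at $x$ is a class $[\phi]$ of charts modulo postcomposition with model maps. The charts with no break at $x$ form the standard structure $o(x)$. A piecewise model homeomorphism $g$ sends a structure $[\phi]$ at $x$ to the structure $g[\phi]=[\phi\circ g^{-1}]$ at $gx$.

A *configuration* $c$ assigns a structure to each point. Its *support* is $\{x:c(x)\neq o(x)\}$. The group acts on configurations by $(g\cdot c)(gx)=g\,c(x)$. We put $C_g=g\cdot o$. Its support is $\operatorname{Br}(g^{-1})$. Consequently, $C_{w_k}$ and $C_{w_{k-1}}$ differ exactly on $w_{k-1}\operatorname{Br}(g_k^{-1})$.

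In the affine setting, $[\phi]$ is determined by the number $J_\phi(x)$. The action becomes
$$(g\cdot c)(gx)=c(x)-J_g(x),$$
and $C_g=J_{g^{-1}}$, as in the introduction. With the convention $*-t=*$, the limit configuration is a boundary variable:
$$C_\infty(w_nx)=C_\infty^{(n)}(x)-J_{w_n}(x).\tag{4}$$

**Lemma 4 (unique continuation).** *Let $f,g$ be piecewise model homeomorphisms of the circle that agree on some arc. Suppose that at every $x$ with $f(x)=g(x)$ there is a structure $s$ with $fs=gs$. Then $f=g$.*

*In particular, for any function $\Phi$, a piecewise affine solution of $J_f(x)=\Phi(x,f(x))$ is determined by its value and its right derivative at one point.*

*Proof.* Suppose that $h=g^{-1}f$ is not the identity. Let $x$ be the right endpoint of a maximal arc on which $h$ is the identity. Then $h$ fixes a structure $[\phi]$ at $x$, so $\phi h\phi^{-1}$ is the germ of a model map. This germ is the identity to the left of $\phi(x)$, hence also to the right. This contradicts maximality. ∎

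**Lemma 5.** *A piecewise affine group that has a finite orbit of finitely supported configurations preserves a probability measure on the circle.*

*Proof.* If $c$ is in that orbit, then $\|J_g\|_1\le\|c\|_1+\|g\cdot c\|_1$ is bounded in $g$. The function $\log_2g'$ has total variation $\|J_g\|_1$, and $\int g'=1$. Therefore
$$|\log_2g'|\le\|J_g\|_1.\tag{5}$$
So the group is uniformly bi-Lipschitz. Its closure is a compact group, which preserves a probability measure. ∎

## 4. The groups F and T

Let $\mu$ have finite first moment on $T$, and let $G$ be the group generated by its support.

### 4.1 Separating the past from the future

A *standard interval* is an open interval $(k2^{-m},(k+1)2^{-m})\subset(0,1)$. Taking midpoints identifies the standard intervals with $\mathbb D\setminus\{0\}$.

Call $A\subset\mathbb D$ a *tree* if $0\in A$ and every standard interval that meets $A$ has its midpoint in $A$. Unions and intersections of trees are trees. The complement of a tree with $m$ points consists of $m$ standard intervals. The number of trees with $m$ points is a Catalan number and is at most $4^m$.

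A standard interval is *regular* for $g\in T$ if $g$ maps it affinely onto a standard interval. Standard subintervals of a regular interval are regular. Let $K(g)$ consist of $0$ and the midpoints of the intervals that are not regular. This is a finite tree, namely the domain tree of the reduced tree-pair diagram of $g$. Since $g$ sends the midpoint of a regular interval to the midpoint of its image, we have
$$\operatorname{Br}(g)\subset K(g),\qquad gK(g)=K(g^{-1}),\qquad K(gh)\subset K(h)\cup h^{-1}K(g).\tag{6}$$
Both $|K(g)|$ and $\|J_g\|_1$ are subadditive in $g$, so both are $\mu$-integrable.

Define the past tree, the future tree and their intersection by
$$A_n=K(w_n),\qquad B_n=\bigcup_{m>n}K\big((g_{n+1}\cdots g_m)^{-1}\big),\qquad Q_n=A_n\cap B_n .$$
The configuration $C^{(n)}_\infty$ vanishes outside $B_n$. So (4) and (6) give
$$J_{w_n}(x)=0\ \text{ if }x\notin A_n,\qquad J_{w_n}(x)=-C_\infty(w_nx)\ \text{ if }x\notin B_n.\tag{7}$$

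**Lemma 6.** *We have $\mathbb E|Q_n|=o(n)$. Each complementary interval of $Q_n$ is disjoint from $A_n$ or disjoint from $B_n$.*

*Proof.* Take $\Delta(g)=K(g^{-1})$. By (6) and induction,
$$w_nA_n=K(w_n^{-1})\subset E_{\le n},\qquad w_nB_n\subset E_{>n}.$$
Lemma 2 gives the first assertion.

A complementary interval of $Q_n$ is standard, and its midpoint is missing from $A_n$ or from $B_n$. A tree that misses the midpoint misses the whole interval. ∎

### 4.2 Locating one point

For measures on $F$ the next lemma is trivial: take $z=0$ and $Z_n=\{0\}$.

**Lemma 7.** *There are a point $z$ and a number $p>0$ with the following property. For every $\eta>0$ there are $C_\infty$-measurable sets $Z_n$ with*
$$\liminf_n\ \mathbb P\big(w_nz\in Z_n,\ |Z_n|\le e^{\eta n}\big)\ge p .$$

*Proof.* Suppose first that $G$ preserves a probability measure $\lambda$, and take $z\in\operatorname{supp}\lambda$. The rotation number is then a homomorphism on $G$ [Gh]. An element of its kernel has a fixed point and preserves $\lambda$, so it fixes $\operatorname{supp}\lambda$ pointwise. Thus $w_nz$ is a function of the rotation number of $w_n$.

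This rotation number performs a finite-entropy random walk on an abelian group, so its asymptotic entropy is zero. Hence, with probability tending to $1$, it lies in a deterministic set of size at most $e^{\eta n}$.

Now suppose that $G$ preserves no probability measure. Lemma 3 applies to $\mu$ and to $\check\mu$, with $X=\mathbb D$ and $\Delta(g)=\operatorname{Br}(g^{-1})$. So the configurations of both walks stabilize everywhere, and $\operatorname{supp}C_\infty\subset E$.

If $C_\infty$ were almost surely constant, it would be fixed by $G$. It would also be finitely supported, by Lemma 3(a). This contradicts Lemma 5. Since $C_\infty$ and $\check C_\infty$ are independent, there is therefore $z\in\mathbb D$ with
$$p:=\mathbb P\big(C_\infty(z)\ne\check C_\infty(z)\big)>0 .$$
By (4), (1) and $J_{w_n}=C_{w_n^{-1}}$,
$$\mathbb P\big(C_\infty(w_nz)\ne0\big)=\mathbb P\big(C_\infty(z)\ne C_{\check w_n}(z)\big)\longrightarrow p .$$
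Take $Z_n=L_n\cap\operatorname{supp}C_\infty$, where $L_n$ is given by Lemma 3(b) for $Z=\{z\}$. ∎

### 4.3 Proof of Theorem A

Fix $\eta>0$, an integer $M>\mathbb E\|J_{g_1}\|_1$, and a small $\varepsilon>0$. By Lemma 6 and the law of large numbers, with probability tending to $1$,
$$|Q_n|\le\varepsilon n\qquad\text{and}\qquad\|J_{w_n}\|_1\le Mn .$$
On this event, record the following *code*:

1. the tree $Q_n$;
2. for each complementary interval of $Q_n$, the label $\mathsf a$ if it is disjoint from $A_n$, and the label $\mathsf b$ otherwise;
3. the integers $J_{w_n}(x)$ for $x\in Q_n$;
4. the integer $\log_2w_n'(z+)$, with $z$ as in Lemma 7.

At most $2^m\binom{Mn+m}{m}$ vectors in $\mathbb Z^m$ have $\ell^1$-norm at most $Mn$. Using (5) for item 4, we see that the number of possible codes is at most
$$(2Mn+1)\sum_{m\le\varepsilon n}4^m\cdot2^m\cdot2^m\binom{Mn+m}{m}.$$
If $\varepsilon$ is small enough, this is at most $e^{\eta n}$ for all large $n$.

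A code and the configuration $C_\infty$ together define a function
$$\Phi(x,y)=\begin{cases}\text{the integer recorded at }x&\text{if $x$ is in the recorded tree},\\ 0&\text{if $x$ is in an interval labelled }\mathsf a,\\ -C_\infty(y)&\text{if $x$ is in an interval labelled }\mathsf b.\end{cases}$$
In the last line, read $*$ as $0$. By Lemma 6, intervals labelled $\mathsf b$ are disjoint from $B_n$. So for the true code, (7) gives
$$J_{w_n}(x)=\Phi(x,w_nx)\qquad\text{for every }x.$$

Let $\Lambda_n$ be the set of $f\in T$ such that $f(z)\in Z_n$ and, for some possible code, $f$ has the recorded right derivative at $z$ and solves $J_f(x)=\Phi(x,f(x))$. This set is $C_\infty$-measurable. By Lemma 4, each code and each value $f(z)$ allow at most one $f$. Hence $|\Lambda_n|\le e^{\eta n}|Z_n|$ for large $n$, and Lemma 7 gives
$$\liminf_n\ \mathbb P\big(w_n\in\Lambda_n,\ |\Lambda_n|\le e^{2\eta n}\big)\ge p .$$
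Lemma 1 completes the proof. ∎

### 4.4 Proof of Corollary A′

Kaimanovich uses right actions. Inverting the increments converts his conventions to ours.

**Configurations.** He measures jumps after a change of coordinate $\psi:(0,1)\to\mathbb R$. For each $k\ge1$, it maps $[2^{-k-1},2^{-k}]$ and $[1-2^{-k},1-2^{-k-1}]$ affinely onto unit intervals. The jump of $\psi g\psi^{-1}$ at $\psi x$ is
$$J_g(x)+J_\psi(gx)-J_\psi(x).$$
For dyadic $x$, the value $J_\psi(x)$ depends only on which of $0$ and $1$ are endpoints of the standard interval with midpoint $x$. So for $g\in F$ the displayed jump vanishes outside $K(g)$.

His limit configuration $\widetilde C_\infty$ therefore satisfies
$$J_{w_n}(x)=-\widetilde C_\infty(\psi w_nx)-J_\psi(w_nx)+J_\psi(x)\qquad\text{for }x\notin B_n .$$
The right side is again a function of $(x,w_nx)$. Using it as the last line of $\Phi$, the proof in Section 4.3 shows that $\widetilde C_\infty$ is the Poisson boundary.

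**Ends.** The chain $w_n^{-1}x$ on $\mathbb D\setminus\{0\}$ is transient [K17], and it converges to an end of the Schreier graph [K17, S2]. By Theorem A, it suffices to show that the end field determines $C_\infty$.

Let $\mathcal G$ be the Green function of this chain. Since $\mathcal G(x,y)$ is also the Green function of the reversed chain from $y$ to $x$, we have $\mathcal G(x,y)\le\mathcal G(x,x)$. As in [S1], it follows that
$$\sum_n\mathbb P\big(w_n^{-1}x\in K(g_{n+1}^{-1})\big)\le\mathcal G(x,x)\,\mathbb E|K(g_1)|<\infty.\tag{8}$$

Write $[u]$ for the midpoint of the standard interval with binary address $u$. For a word $v$, let $W_v$ be the set of all points $[uv]$. If the interval $u$ is regular for $g$, then $g[uv]\in W_v$. So $W_v$ has finite edge boundary in the Schreier graph. Hence the end field determines, for every $y$ and $v$, whether $w_n^{-1}y\in W_v$ for all large $n$.

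Fix $x=[u]$ and write $w_n^{-1}x=[u_n]$. By (8), almost surely there is $m$ such that, for all $n\ge m$, the map $w_n^{-1}w_m$ sends the interval $u_m$ affinely onto the interval $u_n$. In particular, $C_\infty(x)=C_{w_m}(x)$.

The map $w_m^{-1}$ is affine on each side of $x$. So there are integers $a,b$ with $b-a=C_{w_m}(x)$ such that, for all large $k$ and all $n\ge m$,
$$w_n^{-1}[u10^k]=[u_n10^{k+a}],\qquad w_n^{-1}[u01^k]=[u_n01^{k+b}].$$
The sets $W_{10^j}$ are pairwise disjoint, and so are the sets $W_{01^j}$. Thus the end field determines $k+a$ and $k+b$ for all large $k$. It therefore determines $C_\infty(x)=b-a$. ∎

## 5. Nonelementary circle groups

### 5.1 Proof of Theorem B

We use the following known facts. Let $G$ be a countable group of circle homeomorphisms with no invariant probability measure, and let $\mu$ be nondegenerate.

* There is a continuous equivariant surjection $\pi$ onto a circle on which $G$ acts minimally and proximally (Antonov, Margulis; see [Gh, Section 5.2]).
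* On that circle there is a boundary variable $\xi$ with nonatomic law [DKN].
* On that circle, with its usual metric $d$, there are $c>0$ and $\theta\in(0,1)$ such that
$$\sup_{x,y}\ \mathbb E\,d(w_kx,w_ky)\le c\,\theta^k\qquad\text{for all }k.\tag{9}$$
This is due to Choi [Ch, Theorem C] and needs no moment condition. We use it in the form [GKS, Theorem 5.1], applied to $\check\mu$.

Let $X$ be a nonempty countable invariant set containing all breakpoints, and let $\Delta(g)=\operatorname{Br}(g^{-1})$. By Lemma 3, $C_{w_n}$ stabilizes everywhere and $\operatorname{supp}C_\infty\subset E$.

**Step 1: with positive probability, $C_\infty$ has infinite support.** Otherwise $C_\infty$ takes only countably many values. By stationarity of its law, the atoms of maximal mass form a finite $G$-invariant set of finitely supported configurations.

In case (i) this contradicts Lemma 5. In case (ii), take a nontrivial element that is the identity on an arc. Some positive power of it fixes one of these configurations, and is therefore trivial by Lemma 4. This is impossible, since a nontrivial circle homeomorphism with a fixed point has infinite order.

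**Step 2: the sets $\pi(E_k)$ shrink to $\xi$.** We have $\xi=w_k\xi^{(k)}$, and $w_k$ is independent of $(g_{k+1},\xi^{(k)})$. Condition on this pair, and apply (9), Markov's inequality and a union bound. For every $r>0$ we get
$$\mathbb P\big(d(\pi x,\xi)>r\text{ for some }x\in E_{k+1}\big)\le\mathbb E\min(1,c\,\theta^kN/r).$$
This is summable by (3).

So almost surely, for every neighbourhood $O$ of $\xi$, we have $C_{w_n}=C_\infty$ outside $\pi^{-1}(O)$ for all large $n$. In particular, every accumulation point of $\operatorname{supp}C_\infty$ lies in $\pi^{-1}(\xi)$. The same statements hold for the reflected walk.

**Step 3: a fixed set separates the past from the future.** This step resembles the treatment of lamplighters over trees in [KW].

Almost surely $\xi\ne\check\xi$. So there is a deterministic open arc $O$ such that, with positive probability, $\xi\in O$, $\check\xi\notin\overline O$ and $\operatorname{supp}C_\infty$ is infinite. Put $U=\pi^{-1}(O)$. On this event, Step 2 provides $a,b\in G$ such that
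$$C_\infty=C_a\text{ outside }U,\qquad C_{\check w_n}=C_b\text{ on $U$ for all large }n.$$
Moreover, $\operatorname{supp}C_\infty$ accumulates at a point of the open set $U$, while $\operatorname{supp}C_b$ is finite. So there is a closed arc $I\subset U\setminus\operatorname{supp}C_b$ whose endpoints $z_1,z_3$ and one interior point $z_2$ lie in $\operatorname{supp}C_\infty$.

There are only countably many choices of $a,b,I,z_2$. Fix one that occurs with positive probability. By (1), there is $p>0$ such that, for every large $n$, the following holds with probability at least $p$:
$$C^{(n)}_\infty=C_a\text{ outside }U,\qquad C_{w_n^{-1}}=C_b\text{ on }U,\qquad C^{(n)}_\infty(z_i)\ne C_b(z_i)\quad(i=1,2,3).$$

**Step 4: reconstruction.** We have $w_n\cdot C^{(n)}_\infty=C_\infty$ and $w_n\cdot C_{w_n^{-1}}=o$. So on the last event, $f=w_n$ satisfies
$$f\,C_a(x)=C_\infty(fx)\ \text{ for }x\notin U,\qquad f\,C_b(x)=o(fx)\ \text{ for }x\in U.\tag{10}$$
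It also satisfies $fz_i\in\operatorname{supp}C_\infty$ for $i=1,2,3$.

Take $L_n$ from Lemma 3(b) for $Z=\{z_1,z_2,z_3\}$. Let $\Lambda_n$ be the set of $f\in G$ that satisfy (10) and map $Z$ into $L_n\cap\operatorname{supp}C_\infty$. This set is $C_\infty$-measurable, and it contains $w_n$ with probability at least $p-o(1)$.

Since $C_b=o$ on $I$, an element $f\in\Lambda_n$ has no breakpoint in $I$. Its restriction to $I$ is therefore determined by the three points $fz_i$. By (10) and Lemma 4, this restriction determines $f$. Hence $|\Lambda_n|\le|E\cap L_n|^3$, and Lemmas 3(b) and 1 complete the proof. ∎

### 5.2 The logarithmic moment is sharp

Let $x_0\in F$ be the standard generator, given in binary by
$$0\omega\mapsto00\omega,\qquad10\omega\mapsto01\omega,\qquad11\omega\mapsto1\omega .$$
Let $h_k$ act as a rescaled copy of $x_0$ on each standard interval of length $2^{-k}$. The *level* of $x\in\mathbb D$ is the least $\ell\ge 0$ with $2^\ell x\in\mathbb Z$. The maps $h_k^{\pm1}$ change levels by at most $1$. They have $3\cdot2^k$ breakpoints, including every point of level at most $k$.

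Let $\mu$ be the average of a finitely supported nondegenerate measure on $T$ and the probability measure proportional to $\sum_{k\ge1}k^{-2}\delta_{h_k}$. Then $H(\mu)<\infty$, and $(\log(1+|\operatorname{Br}(g)|))^s$ is $\mu$-integrable for every $s\in(0,1)$.

For each $x\in\mathbb D$ there is a constant $M$ such that $w_n^{-1}x$ has level at most $Mn$ for all $n\ge1$. The events $\{g_{n+1}=h_k\text{ for some }k\ge Mn\}$ are independent and have probabilities of order $1/n$. Almost surely infinitely many occur, and each changes the configuration at $x$. Thus $C_\infty\equiv*$ on $\mathbb D$. The Poisson boundary is nevertheless nontrivial, since it has the circle as a quotient.

## 6. The group V

For $g\in V$, put $D(g)=\{u:g\iota_u\notin\mathcal A\}$. This is a finite set of words, closed under taking prefixes. A *leaf* of such a set $D$ is a word outside $D$ whose proper prefixes all lie in $D$. There are $|D|+1$ leaves, and their cylinders partition $\{0,1\}^{\mathbb N}$. The relation $g\iota_u=\iota_v$ is a bijection between the leaves $u$ of $D(g)$ and the leaves $v$ of $D(g^{-1})$.

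In this section $X=Y$ and $\Delta(g)=\mathcal A\,\triangle\,g\mathcal A$, so that $E_k=w_{k-1}\mathcal A\,\triangle\,w_k\mathcal A$. The quantity $|\Delta(g)|=2|D(g)|$ is subadditive, and hence bounded by a constant times the word length.

Call $y\iota_0$ and $y\iota_1$ the *children* of $y\in Y$. The following properties hold for each set $g\mathcal A$, and so pass to $\mathcal A_\infty$.

* **(P1)** Children of elements of $\mathcal A_\infty$ belong to $\mathcal A_\infty$.
* **(P2)** Each $y\in Y$ is a child of at most one element of $\mathcal A_\infty$.
* **(P3)** Distinct elements of $\mathcal A_\infty$ have distinct images.

### 6.1 Proof of Theorem C(a)

The map $y\mapsto y(000\cdots)$ is equivariant, and $V$ preserves no probability measure on the Cantor set. So Lemma 3 applies. It shows that $w_n\mathcal A$ converges pointwise to $\mathcal A_\infty$, and that $\mathbb P(\iota_u\in\mathcal A_\infty)>0$ for some nonempty word $u$.

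The law of $\mathcal A_\infty$ is stationary and $\mu$ is nondegenerate, so this law is quasi-invariant. Some element of $V$ sends $\iota_u$ to $\iota_0$. Hence $\mathbb P(\iota_0\in\mathcal A_\infty)>0$.

Choose $h\ne e$ with $h\iota_0=\iota_0$. The maps $\iota_1$ and $h\iota_1$ are distinct and have the same image. By (P3), they cannot both belong to $\mathcal A_\infty$. Quasi-invariance now gives
$$\mathbb P(\iota_0\in\mathcal A_\infty,\ \iota_1\notin\mathcal A_\infty)>0 .$$
In the same way, $\mathbb P(\iota_1\in\check{\mathcal A}_\infty,\ \iota_0\notin\check{\mathcal A}_\infty)>0$.

By (1), with probability bounded below for large $n$, both $\iota_0$ and $\iota_1$ belong to $w_n^{-1}\mathcal A\,\triangle\,\mathcal A^{(n)}_\infty$. On this event,
$$w_n\iota_0,\ w_n\iota_1\in\mathcal A\,\triangle\,\mathcal A_\infty\subset E .$$
Take $L_n$ from Lemma 3(b) for $Z=\{\iota_0,\iota_1\}$, and put
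$$\Lambda_n=\{f\in V:\ fZ\subset L_n\cap(\mathcal A\,\triangle\,\mathcal A_\infty)\}.$$
An element $f$ is determined by $f\iota_0$ and $f\iota_1$, so $|\Lambda_n|\le|E\cap L_n|^2$. Lemmas 3(b) and 1 complete the proof. ∎

### 6.2 Proof of Theorem C(b)

Let $\mu$ be finitely supported. Elements of $V$ can permute their pieces arbitrarily, so we need a quantitative version of Lemma 2. It comes from the standard equations for probabilistic pushdown automata [EKM]. See [BKKV] for related tail bounds.

**Lemma 8.** *For a word $u$, let $\tau_u=\inf\{k\ge1:w_k^{-1}\iota_u\notin\mathcal A\}$. There are $c,\delta>0$ such that $\mathbb P(k<\tau_u<\infty)\le ck^{-\delta}$ for all $k\ge1$.*

*Proof.* Consider an automaton whose stack initially holds $u\#$, with the first letter on top and a bottom marker $\#$. In its idle state it draws $g$ with law $\mu$. It then pops letters until the popped word $a$ is outside $D(g^{-1})$. It pushes the word $b$ with $g^{-1}\iota_a=\iota_b$, and returns to the idle state. If it pops $\#$, it halts.

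The stack is emptied exactly when $\tau_u<\infty$, and in that case $\tau_u$ is the number of draws. The automaton has finitely many states and finitely many rules $pZ\to q_0Z_1\cdots Z_j$, where $p,q_0$ are states, $Z,Z_i$ are stack symbols, and $j\ge0$.

Fix $s\in[0,1]$. Weight each rule by its probability, multiplied by $s$ if the rule is a draw. Let $\Gamma_{pZq}(s)\in[0,1]$ be the total weight of the runs from state $p$ with stack $Z$ to state $q$ with empty stack. Decomposing runs by their first rule gives the finite polynomial system
$$\Gamma_{pZq}=\sum_{pZ\to q_0Z_1\cdots Z_j}\text{weight}\cdot\sum_{\substack{q_1,\dots,q_j\\ q_j=q}}\ \prod_{i=1}^j\Gamma_{q_{i-1}Z_iq_i}.$$
For $j=0$, the inner sum is $1$ if $q_0=q$ and $0$ otherwise. Iterating the system from zero sums the runs in order of the depth of this decomposition. So $\Gamma$ is the least nonnegative solution.

Being the least nonnegative solution is a first-order condition over $\mathbb R$. By the Tarski–Seidenberg theorem, each $\Gamma_{pZq}$ is a semialgebraic function of $s$. The function
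$$f(s)=\mathbb E[s^{\tau_u};\ \tau_u<\infty]$$
is a polynomial in the $\Gamma_{pZq}$, so it is semialgebraic. It is also continuous on $[0,1]$.

By the Łojasiewicz inequality [BCR, Section 2.6], a continuous semialgebraic function on a compact interval is Hölder. Hence $f(1)-f(s)\le c'(1-s)^\delta$. Finally,
$$(1-e^{-1})\,\mathbb P(k<\tau_u<\infty)\le f(1)-f(1-1/k)\le c'k^{-\delta}.\qquad∎$$

Now put
$$Q_n=\{u:\ w_n\iota_u\notin\mathcal A\cup\mathcal A_\infty\}\subset D(w_n).$$
By (P1), this set is closed under taking prefixes.

Let $y=w_n\iota_u$ with $u\in Q_n$. Let $j\in\{1,\dots,n\}$ be the largest index with $y\notin w_{j-1}\mathcal A$. Then $y=w_j\iota_v$ for some $v\in D(g_j)$. The time $\tau_v$, computed from the increments $g_{j+1},g_{j+2},\dots$, exceeds $n-j$. It is finite because $y\notin\mathcal A_\infty$.

The pair $(j,v)$ determines $u$, and $v$ ranges over a fixed finite set. So Lemma 8 gives $\mathbb E|Q_n|=O(n^{1-\delta})$ for some $\delta\in(0,1)$.

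Fix $M$ such that $|D(w_n)|\le Mn$ always, and fix $\varepsilon>0$. By the last estimate and Lemma 2, with probability tending to $1$,
$$|Q_n|\le n/\log^2n\qquad\text{and}\qquad|E_{\le n}\cap E_{>n}|\le\varepsilon n .$$
On this event we recover $w_n$ from $\mathcal A_\infty$ and a short code, in three stages.

**Stage 1: find $D(w_n^{-1})$.** Explore the binary tree depth first, starting from the empty word. At each visited word $v$, ask whether $v\in D(w_n^{-1})$, and visit its children if so. There are at most $2Mn+1$ questions.

Guess "yes" exactly when $\iota_v\notin\mathcal A_\infty$. A guess can be wrong in two ways.

* We have $v\in D(w_n^{-1})$ and $\iota_v\in\mathcal A_\infty$. Then $\iota_v$ lies in $\mathcal A$ and in $\mathcal A_\infty$, but not in $w_n\mathcal A$. Hence $\iota_v\in E_{\le n}\cap E_{>n}$.
* The word $v$ is a leaf of $D(w_n^{-1})$ and $\iota_v\notin\mathcal A_\infty$. Then $\iota_v=w_n\iota_u$ for a leaf $u$ of $D(w_n)$. By (P1), every proper prefix of $u$ lies in $Q_n$. Hence $u$ is a leaf of $Q_n$.

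So at most $\varepsilon n+|Q_n|+1$ guesses are wrong. Record their positions in the sequence of questions.

**Stage 2: find the pieces of $w_n$ as an unordered set.** Call the maps $w_n\iota_u$, with $u$ a leaf of $Q_n$, the *pieces*. Let $\mathcal F$ be the set of all $w_n\iota_u$ such that $u\notin Q_n$ and $u$ is an element or a leaf of $D(w_n)$. This is a forest whose roots are the pieces. Its terminal vertices are the maps $\iota_v$ with $v$ a leaf of $D(w_n^{-1})$, and these are known from Stage 1.

The parent of a nonroot vertex has the form $w_n\iota_u$ with $u\in D(w_n)\setminus Q_n$, so it belongs to $\mathcal A_\infty$. By (P2), it can be found from the vertex and $\mathcal A_\infty$.

Climb from each terminal vertex in turn, stopping at a root or at a vertex already met. At each new vertex, ask whether it is a root. This finds all the pieces using at most $2Mn+1$ questions, of which $|Q_n|+1$ have the answer "yes". Record the positions of these answers.

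**Stage 3: assemble the pieces.** Record $Q_n$ and the bijection from its leaves to the pieces. This determines $w_n$. The number of possibilities is at most
$$\sum_{m\le n/\log^2n}4^m(m+1)!=e^{o(n)}.$$

For large $n$, Stages 1 and 2 each record a subset of $\{1,\dots,2Mn+1\}$ of size at most $2\varepsilon n$. Given $\eta>0$, we can therefore choose $\varepsilon$ so that there are at most $e^{\eta n}$ codes in total. Let $\Lambda_n$ be the set of elements of $V$ obtained from $\mathcal A_\infty$ and some code. Then $|\Lambda_n|\le e^{\eta n}$ and $\mathbb P(w_n\in\Lambda_n)\to1$. Lemma 1 completes the proof. ∎

### 6.3 Proof of Corollary D

Let $\mu$ be symmetric and finitely supported, and let its support generate $G\le V$. Put $h(y)=\mathbb P(y\in\mathcal A_\infty)$. By Theorem C(b), the walk is Liouville if and only if $h$ takes only the values $0$ and $1$.

Fix a $G$-orbit $O\subset Y$. The chain $w_n^{-1}y$ on $O$ is irreducible and symmetric. Denote its transition operator by $P$ and its Dirichlet form by $\mathcal E_\mu$. The function $f=\mathbf 1_{\mathcal A\cap O}$ changes value across only finitely many edges, and
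$$h(y)=\mathbb P\big(f(w_n^{-1}y)=1\text{ for all large }n\big).$$

If the chain is recurrent, then $h\equiv1$ on $O$ when $O\subset\mathcal A$, and $h\equiv0$ on $O$ otherwise.

Suppose that the chain is transient. The function $h$ is harmonic. If it takes only the values $0$ and $1$ on $O$, then it is constant there by the maximum principle. Conversely, if it is constant on $O$, then its value is $0$ or $1$ by Lévy's zero–one law.

By transience, $f(w_n^{-1}y)$ is eventually constant. So $h=\lim P^nf$, and $f-h$ is the Green potential of the finitely supported function $f-Pf$. Such a potential is a limit of finitely supported functions in the Dirichlet seminorm [Wo, Section 2]. The harmonic function $h$ is orthogonal to all finitely supported functions. Therefore
$$\mathcal E_\mu(h)=\inf\{\mathcal E_\mu(f-\varphi):\ \varphi\text{ finitely supported on }O\}.$$

Thus the walk is non-Liouville if and only if this infimum is positive on some transient orbit. Any two symmetric finitely supported generating measures have Dirichlet forms that are comparable up to constants. So neither the transience of an orbit [Wo, Sections 2–3] nor the positivity of the infimum depends on $\mu$. ∎
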